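\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\title{ON CLOSED GEODESICS IN THE CONFIGURATION SPACE\\ OF THE TWO-DIMENSIONAL IDEAL FLUID}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This note shows that an ideal fluid on a closed hyperbolic surface, once set in motion, never comes back to its initial configuration. Let $M$ be a compact connected oriented Riemannian surface, possibly with boundary. Denote by $\mu$ its area form, by $K$ its curvature, by $n$ the outer normal, and by $\kappa$ the geodesic curvature of $\partial M$ ($\kappa=1$ for the unit disk). The velocity of the fluid obeys the Euler equations
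\begin{equation}\label{euler}
\partial_tu+\nabla_uu+\nabla p=0,\qquad \dive u=0,\qquad \langle u,n\rangle|_{\partial M}=0,\qquad u|_{t=0}=u_0 .
\end{equation}
We use the following classical facts (\cite{Wo}, \cite{EM}; see also \cite[\S5]{KMS}). If $u_0\in H^s$, $s>2$, the solution exists for all $t$, and it is smooth if $u_0$ is. Its flow $g_t$ lies in the group $\D$ of area preserving $H^s$ diffeomorphisms, and $(g_t,\dot g_t)$ depends smoothly on $(t,u_0)$. The map $\Exp:u_0\mapsto g_1$ satisfies $g_t=\Exp(tu_0)$ and is a diffeomorphism near $0$. By Arnold's theorem \cite{Ar}, $g_t$ is a geodesic of the $L^2$ metric on $\D$. Its speed is $\|u_0\|$, where $\|\cdot\|$ stands for the $L^2$ norm.

Rigid motions of the sphere, the flat torus, the disk and the annulus give closed geodesics in $\D$. Khesin, Misio\l ek and Shnirelman \cite[\S5.3]{KMS} asked whether a closed geodesic exists when $M$ has genus at least two, or is a plane domain with at least two holes, and they suggested looking for a Lyapunov function. We construct such a function.

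\begin{theorem}\label{main}
Let $\chi(M)<0$, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] $K\equiv-1$, and $\partial M$ is empty or satisfies $\kappa\ge0$;
\item[(b)] $M$ is closed, and the eigenvalues of the Hessian of $\Delta^{-1}(K-\bar K)$ exceed $\bar K/2$, where $\bar K<0$ is the mean value of $K$;
\item[(c)] $M$ is the unit disk with holes of a sufficiently small radius $\rho$ centered at given distinct interior points of a diameter, or a smooth domain sufficiently $C^1$-close to such a one.
\end{itemize}
Then no nonconstant geodesic passes twice through the same point of $\D$. In particular, $\D$ has no closed geodesics.
\end{theorem}

On closed surfaces the fluid cannot even return to a fixed neighborhood of its initial configuration.

\begin{theorem}\label{never}
Let $s>4$. Let $M$ be a closed surface as in (a) or (b), or the torus $\T^2=\R^2/2\pi\mathbf Z^2$; on the torus, consider only velocities with zero mean. There is $\eps>0$ such that if $\|v_0\|_{H^s}<\eps$ and $\Exp u_0=\Exp v_0$ for some $u_0\in H^s$, of any size, then $u_0=v_0$.
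\end{theorem}

So every point of $\mathcal U=\Exp\{\|v_0\|_{H^s}<\eps\}$ is joined to the identity by exactly one geodesic, and $g_t\in\mathcal U$ precisely when $|t|\,\|u_0\|_{H^s}<\eps$. The inverse function theorem gives uniqueness only among velocities which are small in $H^s$.

Theorem \ref{main} answers the question of \cite{KMS} for all closed hyperbolic surfaces, and for a nonempty open set of geometries for each genus $\ge2$ and each number $\ge2$ of holes. It does not cover every metric or every plane domain. For an arbitrary closed surface we exclude only short closed geodesics.

\begin{theorem}\label{short}
Let $M$ be any closed surface and $s>4$. There is $\eps>0$ such that if $\|v_0\|_{H^s}<\eps$, $u_0\in H^s$, $\|u_0\|_{L^2}<\eps$ and $\Exp u_0=\Exp v_0$, then $u_0=v_0$. In particular, every closed geodesic in $\D$ has length at least $\eps$.
\end{theorem}

Earlier results on irreversibility concern special or generic solutions. Nadirashvili \cite{Na} found wandering solutions in an annulus. The Lyapunov functions of \cite{MSY} live on the boundary, and those of \cite{Sh1} follow weak singularities of the flow. Drivas, Elgindi and Jeong \cite{DEJ} proved twisting near stable steady flows, and Alazard and Said \cite{AS} proved generic growth of the vorticity gradient on the torus. Steady flows which give closed geodesics are discussed in \cite{DE}.

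Shnirelman \cite{Sh2} proved that $\Exp$ is analytic by Lichtenstein's reduction \cite{Li}. In it the Euler equations become a first order equation for $g_t$, with the vorticity as a frozen parameter. We also use that the vorticity is frozen. We follow the Jacobi matrix of $g_t$ along trajectories, and compare an arbitrary geodesic with the small one supplied by the implicit function theorem. Complex values of time are not needed for our estimates; analyticity enters only in Remark (2).

The Lyapunov function pairs the frozen vorticity with the rotation angle of the Jacobi matrix and with the action of a trajectory. These ingredients have a history. The angle is that of Ruelle \cite{Ru}. Its covariant differential is the mean curvature form of the graph of $g_t$ (cf.\ \cite{Wa}). Angle and action on hyperbolic surfaces were combined by Py \cite{Py} to construct quasi-morphisms. For $\lambda=0$ and the dilation field $Y$, formula \eqref{mono} below is a version of the scaling conservation law of Shankar \cite{Sha}.

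\section{Proof of nonexistence of closed geodesics}

We identify vector fields with 1-forms and write $*z=\iota_z\mu$, $dz=\omega_z\mu$. Tangent planes are regarded as complex lines. In a local unit frame, the derivative of a divergence free field $z$ has the form
\[
\nabla_\xi z=iw_z\xi+S_z\bar\xi,\qquad w_z=\omega_z/2 .
\]
Let $g\in\D$. Choose unit frames $e$ near $x$ and $e'$ near $g(x)$. Their connection forms are defined by $\nabla e=i\beta e$ and $\nabla e'=i\beta'e'$, so that $d\beta$ and $d\beta'$ equal $-K\mu$. In these frames
\[
Dg\,\xi=a\xi+b\bar\xi,\qquad |a|^2-|b|^2=1 .
\]
Since $a\ne0$, we may put
\[
\sigma(g)=d\arg a+g^*\beta'-\beta,\qquad \nu=b/\bar a .
\]
The 1-form $\sigma(g)$ does not depend on the frames, and $\sigma(Id)=0$. The quantity $\nu$ does not depend on $e$, and it transforms like $S_z$ when $e'$ is rotated. We regard it as a tensor at the point $g(x)$. Note that $|\nu|<1$. Define
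\begin{equation}\label{defQ}
\theta_\nu[z]=w_z+\im(S_z\bar\nu),\qquad Q_\nu[z]=|S_z+iw_z\nu|^2+(1-|\nu|^2)w_z^2\ge0 .
\end{equation}

Now fix real numbers $\lambda$, $c$ and a smooth vector field $Y$ such that
\begin{equation}\label{divY}
\dive Y=c+\lambda K ,
\end{equation}
and set $\alpha=*Y$ and
\[
\tau(g)=\lambda\sigma(g)+g^*\alpha-\alpha .
\]
This form is closed, because $d\sigma(g)=K\mu-g^*(K\mu)$ and $g^*\mu=\mu$. Along a solution of \eqref{euler}, let $\nu$ be the tensor of $g_t$, and put
\[
f=\lambda\theta_\nu[u]+\alpha(u),\qquad F_T(x)=\int_0^Tf(t,g_t(x))\,dt .
\]

\begin{theorem}\label{lyap}
For every solution of \eqref{euler} with $u_0\in H^s$, $s>2$,
\begin{equation}\label{mono}
\begin{split}
\int_Mu_0\wedge\tau(g_T)+\int_{\partial M}F_Tu_0
&=\int_0^T\!\!\int_M\Big(\lambda Q_\nu[u]+\langle\nabla_uY,u\rangle+\frac c2|u|^2\Big)\\
&\quad+\frac12\int_0^T\!\!\int_{\partial M}\big(\langle Y,n\rangle+\lambda\kappa\big)|u|^2 .
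\end{split}
\end{equation}
\end{theorem}

\begin{corollary}\label{crit}
Let $\chi(M)<0$. Suppose that \eqref{divY} holds with $\lambda\ge0$, and that for some $\gamma>0$
\begin{equation}\label{cond}
\langle\nabla_\xi Y,\xi\rangle+\frac c2|\xi|^2\ge\gamma|\xi|^2\ \text{ on }TM,\qquad \langle Y,n\rangle+\lambda\kappa\ge0\ \text{ on }\partial M .
\end{equation}
If $g_T=Id$ for some $T>0$, then $u_0=0$.
\end{corollary}

\begin{proof}
By conservation of energy, the right side of \eqref{mono} is at least $\gamma T\|u_0\|^2$. As $\tau(Id)=0$, it suffices to show that $F_T(x)=0$ for $x\in\partial M$.

For any loop $\ell$ based at $x$, the map $(t,r)\mapsto g_t(\ell(r))$ is defined on a torus. Hence the trajectory of $x$ is central in $\pi_1(M,x)$. This group is free of rank at least two, so its center is trivial. A boundary circle has infinite order in it. Therefore the trajectory is contractible within its boundary circle.

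Take the unit tangent to this circle for both $e$ and $e'$. Then $a+b>0$, so $a=(a+b)/(1+b/a)$ has positive real part, and $\arg a$ returns to $0$ at time $T$. By formula \eqref{angle} below, $F_T(x)$ is then the integral of $\lambda\beta'+\alpha$ over the trajectory, which vanishes.
\end{proof}

\begin{corollary}\label{apriori}
If $M$ is closed and the hypotheses on $\lambda,c,Y$ of Corollary \ref{crit} hold, then every solution satisfies
\[
\gamma T\|u_0\|\le\|\tau(g_T)\|,\qquad T>0.
\]
For $K\equiv-1$, every geodesic from $Id$ to $g$ has length at most $2\|\sigma(g)\|$.
\end{corollary}

\begin{proof}
Apply the Cauchy--Schwarz inequality to the left side of \eqref{mono}. For $K\equiv-1$ take $\lambda=c=1$, $Y=0$, $\gamma=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $g_{t_1}=g_{t_2}$, then the flow $g_{t_1+t}\circ g_{t_1}^{-1}$ returns to $Id$. So we only have to verify \eqref{divY} and \eqref{cond}. In case (a) take $\lambda=c=1$, $Y=0$. In case (b) take $\lambda=1$, $c=-\bar K$, $Y=\nabla\Delta^{-1}(K-\bar K)$.

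In case (c) take $\lambda=0$, $c=1$. If $\dive Y=1$, the symmetric part of $\nabla Y$ has eigenvalues $\frac12\pm|S_Y|$, where $S_Y$ is the antilinear part of $\nabla Y$. We shall construct $Y$ with $\dive Y=1$, $|S_Y|<1$ and $\langle Y,n\rangle>0$.

Let the centers $p_j$ lie on the $x_1$-axis, and let $\nabla^\perp=(-\partial_2,\partial_1)$. Start with the field $(0,x_2)$, for which $|S|=1/2$. In the coordinate $y=x-p_j$ it equals $y/2+\nabla^\perp(y_1y_2/2)$. In small disjoint disks about the $p_j$ replace it by
\[
y/2+\nabla^\perp\big(\Lambda(|y|)\,y_1y_2/2\big).
\]
Here $0\le\Lambda\le1$, $\Lambda=0$ near $0$, $\Lambda=1$ near the rim, and $r|\Lambda'|+r^2|\Lambda''|\le\epsilon$; a slowly varying function of $\log r$ has these properties. Then add $-\epsilon\nabla^\perp(\Lambda_0x_1x_2)$, where $\Lambda_0$ is a fixed cutoff equal to $1$ near the unit circle and to $0$ on the small disks.

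For small fixed $\epsilon$, the resulting field $Y_1$ has $\dive Y_1=1$ and $|S_{Y_1}|\le3/4$. It equals $y/2$ near each $p_j$, and on the unit circle
\[
\langle Y_1,n\rangle=x_2^2+\epsilon(x_1^2-x_2^2)\ge\epsilon .
\]
Finally put
\[
Y=Y_1-\frac{3\rho^2}{4}\sum_j\frac{x-p_j}{|x-p_j|^2}.
\]
The $j$-th correction is divergence free on $M$ and has $|S|=\frac34\rho^2|x-p_j|^{-2}$. Since $S_{Y_1}=0$ near $p_j$, we get $|S_Y|\le\frac34+O(\rho^2)$ on $M$. On the holes $\langle Y,n\rangle=\rho/4+O(\rho^2)$, and on the unit circle $\langle Y,n\rangle\ge\epsilon-O(\rho^2)$. For small $\rho$ the required inequalities are strict, so they survive a $C^1$-small change of the boundary.
\end{proof}

We turn to Theorem \ref{lyap}. It rests on two lemmas.

\begin{lemma}\label{kin}
Along the flow $g_t$ of $u$,
\begin{align}
\partial_t\arg a+\beta'(u)\circ g_t&=\theta_\nu[u]\circ g_t,\label{angle}\\
(\partial_t+\nabla_u)\nu&=R_\nu[u],\qquad R_\nu[z]:=S_z+2iw_z\nu-\bar S_z\nu^2,\label{ricc}\\
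\partial_t\tau(g_t)&=g_t^*(df+c*\!u).\label{dtau}
\end{align}
Moreover, for every divergence free $z$,
\begin{equation}\label{alg}
|\theta_\nu[z]|\le2Q_\nu[z]^{1/2},\qquad |R_\nu[z]|\le3Q_\nu[z]^{1/2},\qquad |S_z|\le|w_z|+Q_\nu[z]^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The covariant time derivative of $Dg_t$ is $\nabla u\circ Dg_t$. This means that
\[
\dot a+i\beta'(u)a=iw_ua+S_u\bar b,\qquad \dot b+i\beta'(u)b=iw_ub+S_u\bar a ,
\]
which gives \eqref{angle} and \eqref{ricc}. By \eqref{angle} and Cartan's formula,
\[
\partial_t\sigma(g_t)=g_t^*\big(d\theta_\nu[u]-K*\!u\big),\qquad
\partial_tg_t^*\alpha=g_t^*\big(d(\alpha(u))+(c+\lambda K)*\!u\big),
\]
and \eqref{dtau} follows. With $P=S_z+iw_z\nu$ we have
\[
\theta_\nu[z]=(1-|\nu|^2)w_z+\im(P\bar\nu),\qquad R_\nu[z]=P-\nu^2\bar P+i\nu(1-|\nu|^2)w_z .
\]
These formulas imply \eqref{alg}.
\end{proof}

\begin{lemma}\label{parts}
Let $z\in C^2$ be divergence free and tangent to $\partial M$, and let $X$ be any $C^1$ field. Then
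\begin{align}
\int_M\omega_z\,\theta_\nu[z]&=\int_M\Big(Q_\nu[z]+\frac K2|z|^2\Big)+\frac12\int_{\partial M}\kappa|z|^2,\label{boch}\\
\int_M\omega_z\,\mu(X,z)&=\int_M\Big(\langle\nabla_zX,z\rangle-\frac{\dive X}2|z|^2\Big)+\frac12\int_{\partial M}\langle X,n\rangle|z|^2 .\label{poh}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{defQ}, $\omega_z\theta_\nu[z]=Q_\nu[z]+w_z^2-|S_z|^2$. Further,
\[
\dive(\nabla_zz)=2|S_z|^2-2w_z^2+K|z|^2,
\]
and $\langle\nabla_zz,n\rangle=-\kappa|z|^2$ on $\partial M$. This proves \eqref{boch}. To get \eqref{poh}, integrate by parts in the identity
\[
\omega_z\mu(X,z)=dz(X,z)=X(|z|^2/2)-\langle\nabla_zz,X\rangle.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{lyap}]
Both sides of \eqref{mono} are continuous in $u_0\in H^s$, so we may assume that $u_0$ is smooth. With $L$ denoting the Lie derivative, the Euler equations say that $(\partial_t+L_u)u$ is exact. Hence $g_t^*u-u_0$ is exact, and $\omega_u\circ g_t=\omega_{u_0}$. By Stokes' formula,
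\[
\int_Mu_0\wedge d(f\circ g_t)=\int_M\omega_uf-\int_{\partial M}(f\circ g_t)\,u_0 .
\]
The form $g_t^*(*u)$ is closed and its restriction to $\partial M$ vanishes. Therefore
\[
\int_Mu_0\wedge g_t^*(*u)=\int_Mg_t^*(u\wedge*u)=\|u\|^2 .
\]
By \eqref{dtau}, the $T$-derivative of the left side of \eqref{mono} is thus $\int_M\omega_uf+c\|u\|^2$. It remains to apply Lemma \ref{parts} with $z=u$, $X=Y$, and to use \eqref{divY}.
\end{proof}

From now on $M$ is closed and $s>4$, so that velocities and flows are $C^3$. We compare an arbitrary solution $u$ with a solution $v$ for which $\delta=\|v_0\|_{H^s}$ is small. Let $g_t$, $h_t$ be their flows and $\nu$, $\tilde\nu$ the corresponding tensors. Put
\[
z=u-v,\qquad Q=Q_\nu[z],\qquad \eta=(h_t^{-1})^*\tau(h_t).
\]
Constants $C$ do not depend on $u$ and $v$. Since $h_t=\Exp(tv_0)$ and $\dot h_t$ depend smoothly on $v_0$,
\begin{equation}\label{small}
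\|v\|_{C^2}+\|\tilde\nu\|_{C^1}+\|\eta\|_{C^1}\le C\delta,\qquad 0\le t\le1 .
\end{equation}

The form $Q$ degenerates as $|\nu|\to1$, and we have no bound on the deformation produced by $u$. Nevertheless $Q$ controls the vorticity, because each particle starts undeformed and keeps its vorticity afterwards.

\begin{lemma}\label{particle}
Let $\delta$ be small, and suppose that $\int_0^1(Q+\delta^2|z|^2)\,dt\le q^2$ along the trajectory $g_t(x)$. Then, along this trajectory and for $0\le t\le1$,
\[
|\nu-\tilde\nu|\le Cq,\qquad \operatorname{osc}w_z\le C\delta\int_0^1|z|\,dt,\qquad |w_z|\le C(q+q^2).
\]
\end{lemma}

\begin{proof}
By \eqref{ricc} for the two flows,
\[
(\partial_t+\nabla_u)(\nu-\tilde\nu)=R_\nu[z]+\big(R_\nu[v]-R_{\tilde\nu}[v]\big)-\nabla_z\tilde\nu .
\]
By \eqref{alg} and \eqref{small}, the right side is bounded by $3Q^{1/2}+C\delta|\nu-\tilde\nu|+C\delta|z|$. Gronwall's inequality gives $|\nu-\tilde\nu|\le C_1q\sqrt t$.

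Each vorticity is carried by its own flow, so $(\partial_t+\nabla_u)w_z=-\nabla_zw_v$. This gives the second estimate.

For $t\le t_*=\min\{1,(4C_1q)^{-2}\}$ we have $|\nu|\le1/2$, and hence $Q\ge\frac34w_z^2$. So at some moment $|w_z|\le2q/\sqrt{t_*}\le C(q+q^2)$. Together with the second estimate, this proves the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Take $\lambda=1$, $c=-\bar K$ and $Y=\nabla\Delta^{-1}(K-\bar K)$; no sign condition is needed now. Let $\delta<\eps$, $\|u_0\|<\eps$ and $g_1=h_1$. Set
\[
q(x)^2=\int_0^1(Q+|z|^2)(t,g_t(x))\,dt,\qquad Z^2=\int_0^1\|z\|^2dt,\qquad N=\|q\| .
\]
Then $Z\le C\eps$ and $N^2=Z^2+\iint Q$, where double integrals are over $[0,1]\times M$. We must show that $Z=0$.

\medskip
\emph{Step 1: $N\le CZ$.} The form $\zeta=(g_t^{-1})^*\tau(g_t)-\eta$ is closed, and it vanishes at $t=0$ and $t=1$. Use \eqref{dtau} for both flows and the identity $L_z\eta=d(\eta(z))$. This gives
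\begin{equation}\label{zeta}
\begin{gathered}
(\partial_t+L_u)\zeta=d\varphi+c*\!z,\\
\varphi=\theta_\nu[z]+\im\big(S_v\overline{(\nu-\tilde\nu)}\big)+(\alpha-\eta)(z).
\end{gathered}
\end{equation}
By the Euler equations for $u$ and $v$, the form $(\partial_t+L_u)z+\omega_v*\!z$ is exact. Integrating $\frac d{dt}\int_Mz\wedge\zeta$ over $[0,1]$, we obtain
\[
\iint\omega_z\varphi+cZ^2+\iint\omega_v\,\zeta(z)=0 .
\]
Apply \eqref{boch} to the first term of $\varphi$, and \eqref{poh} with $*X=\alpha-\eta$ to the last. By \eqref{small},
\begin{equation}\label{rel}
\iint Q\le CZ^2+C\delta\iint|w_z|\,|\nu-\tilde\nu|+\Big|\iint\omega_v\,\zeta(z)\Big| .
\end{equation}
On each trajectory Lemma \ref{particle} gives
\[
|w_z|\,|\nu-\tilde\nu|\le C(q+q^2)\min\{q,1\}\le Cq^2 .
\]
So the middle term of \eqref{rel} is at most $C\delta N^2$.

For the last term write $*z=d\psi+k$, where $\psi$ has zero mean and $k$ is a harmonic form. Then $\|\psi\|+\|k\|_{L^\infty}\le C\|z\|$. Put $H=c\int_0^tk\,dt'$. By \eqref{zeta}, $\zeta=H+d\Xi$, where
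\[
(\partial_t+\nabla_u)\Xi=\varphi+c\psi-H(u),\qquad \Xi|_{t=0}=0 .
\]
By \eqref{alg} and Lemma \ref{particle}, $\iint\varphi^2\le CN^2$. Since the flow preserves area and $\|u\|<\eps$, we get $\|\Xi\|+\|H\|_{L^\infty}\le CN$ for all $t$. Hence
\[
\Big|\iint\omega_v\,\zeta(z)\Big|=\Big|\iint\big(\omega_vH(z)-\Xi\,\nabla_z\omega_v\big)\Big|\le C\delta N^2 .
\]
Thus $N^2\le CZ^2+C\delta N^2$, which proves the claim for small $\eps$.

\medskip
\emph{Step 2: on every trajectory, $|w_z|\le C(\delta+q)q$.} Fix a small $q_0>0$. For $q(x)\ge q_0$ the claim follows from Lemma \ref{particle}.

Let $q=q(x)<q_0$. Then $|\nu|\le1/2$ on the whole trajectory, so $\int_0^1(|z|+|\nabla z|)\,dt\le Cq$ along it. The points $g_t(x)$ and $h_t(x)$ stay within distance $C(\delta+q)$ of $x$. By Gronwall's inequality they stay within distance $Cq$ of each other.

Use normal coordinates centered at $x$, and let $\partial z$ be the matrix of partial derivatives of $z$. The matrices $A=Dg_t(x)$ and $B=Dg_t(x)-Dh_t(x)$ satisfy $|A-I|\le C(\delta+q)$ and
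\[
\dot B=\partial z(g_t)A+\big(\partial v(g_t)-\partial v(h_t)\big)A+\partial v(h_t)B,\qquad B(0)=0 .
\]
Hence $|B|\le Cq$. Since also $B(1)=0$, we get
\[
\Big|\int_0^1\partial z(g_t)\,dt\Big|\le C(\delta+q)q .
\]
Along the trajectory, $2w_z$ differs from $\partial_1z^2-\partial_2z^1$ by at most $C(\delta+q)(|z|+|\nabla z|)$. So $|\int_0^1w_z\,dt|\le C(\delta+q)q$. The claim follows, as $\operatorname{osc}w_z\le C\delta q$.

Integrating over all trajectories and using Step 1, we find
\begin{equation}\label{l1w}
\|\omega_z\|_{L^1}\le C(\delta N+N^2)\le C\eps Z,\qquad 0\le t\le1 .
\end{equation}

\medskip
\emph{Step 3: $\|z\|_{L^1}\le C\eps Z$ for all $t$.} Let $X$ be a harmonic field with $\|X\|=1$. Then
\[
\Big|\frac d{dt}\int_M\langle z,X\rangle\Big|=\Big|\int_M\big(\langle\nabla_uX,u\rangle-\langle\nabla_vX,v\rangle\big)\Big|\le C\eps\|z\| .
\]
Let $\ell_x$ be the loop which goes out along $g_t(x)$ and comes back along $h_t(x)$. Since both flows preserve area,
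\[
\iint\langle z,X\rangle=\int_M\Big(\oint_{\ell_x}X\Big)\mu(x).
\]
All the loops $\ell_x$ are freely homotopic. One of them is short, because $\min q\le CN\le C\eps$. So they are contractible, and $\iint\langle z,X\rangle=0$.

It follows that the harmonic part of $z$ is bounded by $C\eps Z$ for all $t$. The rest of $z$ is obtained from $\omega_z$ by the Biot--Savart operator. Its kernel is $O(\operatorname{dist}^{-1})$, so it is bounded in $L^1$, and \eqref{l1w} completes the step.

\medskip
\emph{Step 4.} Suppose $Z>0$. Let $m=\eps^{1/3}Z$ and $E_t=\{|z(t,\cdot)|>m\}$. By Step 3, $\mu(E_t)\le C\eps^{2/3}$. By \eqref{alg}, $|\nabla z|\le C(|\omega_z|+Q^{1/2})$. The embedding $W^{1,1}(M)\subset L^2(M)$ gives
\[
\|(|z|-m)_+\|\le C\int_{E_t}(|z|+|\nabla z|)\le C\eps Z+C\eps^{1/3}\|Q^{1/2}\| .
\]
Hence $\|z\|\le C\eps^{1/3}(Z+\|Q^{1/2}\|)$ for every $t$. Squaring and integrating in $t$, we get
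\[
Z\le C\eps^{1/3}N\le C\eps^{1/3}Z .
\]
This is impossible for small $\eps$, so $u=v$. The statement on closed geodesics is the case $v_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{never}]
By Theorem \ref{short}, it suffices to show that $\|u_0\|\le C\delta$ when $\delta$ is small. We have $\|\tau(g_1)\|=\|\tau(h_1)\|\le C\delta$. In cases (a) and (b) the bound therefore follows from Corollary \ref{apriori}.

On the torus take $\lambda=1$, $c=0$, $Y=0$. Let $q(x)^2=\int_0^1Q_\nu[u](t,g_t(x))\,dt$ and $N=\|q\|$. Theorem \ref{lyap} gives $N^2\le C\delta\|u_0\|$. Lemma \ref{particle}, with the zero solution in place of $v$, gives $|\omega_u|\le C(q+q^2)$ on each trajectory. As $u$ has zero mean, the Sobolev inequality and \eqref{alg} yield
\[
\|u_0\|=\int_0^1\|u\|\,dt\le C\iint|\nabla u|\le C(N+N^2)\le C\big(\delta\|u_0\|\big)^{1/2}+C\delta\|u_0\| .
\]
For small $\delta$ this implies $\|u_0\|\le C\delta$.
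\end{proof}

\bigskip

{\bf Remarks.} (1) On a closed surface, \eqref{divY} forces $c=-2\pi\lambda\chi(M)/\mu(M)$. This is how the genus enters. For a rigid rotation of the round sphere, the terms $\lambda Q_\nu[u]$ and $c|u|^2/2$ in \eqref{mono} cancel after integration. On a flat torus, \eqref{mono} shows that a closed geodesic has $Q_\nu[u]\equiv0$. So the uniform translations are the only closed geodesics there.

(2) On $\T^2$ the map $\Exp$ is analytic near $0$ by \cite[Theorem 2.1]{Sh2}, applied to flows independent of $x_3$. By Theorem \ref{never} and the analytic implicit function theorem, after decreasing $\eps$ the {\it full} preimage of $g\in\mathcal U$ is a single field $u_0$, which depends analytically on $g$. Since $\Exp$ commutes with translations, $u_0$ is real-analytic in $x$ whenever $g$ is.

(3) We do not know whether long closed geodesics can occur on a surface with $\chi(M)<0$ which admits no field $Y$ as in Corollary \ref{crit}. Nor do we prove that a distant configuration is reached by some geodesic; for the state of that problem see \cite{DHM}. On a closed hyperbolic surface, Corollary \ref{apriori} bounds the energy of all such geodesics in terms of the configuration alone.

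\end{document}
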